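\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Av}{Av}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rmk}[equation]{Remark}

\title{Non-divergence in unbounded genus\\ and billiards in arbitrary polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
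We prove a non-divergence theorem for large circles in $\SL(2,\R)$-orbits of translation surfaces, with constants that depend neither on the genus nor on the cone angles. It therefore applies to billiards in irrational polygons. Fix any point of any polygon, possibly a vertex. The trajectories from this point that reach a vertex by time $T$ cut the set of directions into gaps. We show that the gap containing almost any given direction has length $T^{-2+o(1)}$. Thus the quadratic growth exponent conjectured by Katok is correct in every polygon, once a set of directions of arbitrarily small measure is discarded.
\end{abstract}

\section{Introduction}

Let $P\subset\R^2$ be a polygon, not necessarily convex or simply connected. A \emph{generalized diagonal} is a billiard trajectory from a vertex to a vertex. Write $N(P,T)$ for the number of generalized diagonals of length at most $T$. Call $P$ \emph{rational} if the linear parts of the reflections in its sides generate a finite group. For such $P$, Masur \cite{Ma1,Ma2} proved that
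\begin{equation}\label{eq:masur}
c_1T^2\le N(P,T)\le c_2T^2
\end{equation}
for large $T$. This paper asks how much of \eqref{eq:masur} survives when $P$ is irrational.

\subsection*{Rational polygons.}
A rational polygon unfolds to a compact translation surface $S$, and counting problems on $S$ reduce to the study of large circles in its $\SL(2,\R)$-orbit. One first shows that these circles do not escape to infinity \cite{KMS,EM,MW}. One then tries to identify their limit. Eskin, Marklof and Morris \cite{EMaMo} did so for branched covers of Veech surfaces, by classifying the measures invariant under the unipotent flow, and obtained exact quadratic asymptotics. Eskin, Mirzakhani and Mohammadi \cite{EMiMo} treated all surfaces with an extra average over the radius, and Solan \cite{So} has announced the removal of this average.

\subsection*{Irrational polygons.}
Here even the first step is missing. The classical proofs of non-divergence use induction on the number of edges in a complex of saddle connections. Their constants deteriorate with the genus, so they say nothing in the limit when an irrational polygon is approximated by rational ones.

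Katok \cite{Ka} proved that $N(P,T)$ grows subexponentially. He conjectured that $N(P,T)=O(T^{2+\epsilon})$; see \cite{Sch}, where Scheglov obtains the bound $O(\exp T^\epsilon)$ for almost every triangle. Gutkin and Rams \cite{GR} obtained the bound $O(T^{2+\epsilon})$ for trajectories to the vertices from \emph{almost every} starting point. Their method averages over that point, so it gives no information at a vertex or at any other prescribed point. The recent theorems on ergodicity and weak mixing of irrational triangles \cite{OA} also concern almost every starting point. Forni \cite{Fo2} has shown that a periodic trajectory always exists, but without a count.

\subsection*{The quadratic exponent.}
Fix $p\in P$. A direction at $p$ is \emph{$T$-singular} if its trajectory reaches a vertex at a time in $(0,T]$. There are finitely many such directions, and when $p$ is a vertex they are the directions of generalized diagonals. The complementary intervals are the \emph{$T$-gaps}. Each gap is a beam that has not been split by time $T$. For a direction $\theta$, let
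\begin{itemize}
\item $I_T(\theta)$ be the $T$-gap containing $\theta$,
\item $\Delta_T(\theta)$ be the angle from $\theta$ to the nearest $T$-singular direction, and
\item $r_T(\theta)$ be the least distance from the trajectory to a vertex during the time interval $[1,T]$.
\end{itemize}

\begin{thm}\label{thm:main}
Let $P$ be any polygon, and let $p$ be any point of $P$. For almost every direction $\theta$ at $p$, as $T\to\infty$,
\[
|I_T(\theta)|=T^{-2+o(1)},\qquad \Delta_T(\theta)=T^{-2+o(1)},\qquad r_T(\theta)=T^{-1+o(1)}.
\]
\end{thm}

No condition is placed on the angles of $P$. At a vertex, the lower bound for $\Delta_T$ is exactly what Katok's conjecture would give through the Borel--Cantelli lemma. In terms of counting, the theorem reads as follows.

\begin{cor}\label{cor:count}
For a set $E$ of directions at $p$, let $n_E(T)$ be the number of $T$-gaps that meet $E$.
\begin{enumerate}
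\item For every $\eta>0$ there is a set $E$, independent of $T$, whose complement has measure less than $\eta$ and for which $n_E(T)=T^{2+o(1)}$.
\item Every set $E$ of positive measure has $n_E(T)\ge T^{2-o(1)}$. In particular, every interval of directions at $p$ contains at least $T^{2-o(1)}$ directions that are $T$-singular.
\end{enumerate}
\end{cor}

\begin{rmk}
We do not prove Katok's conjecture as he stated it. Our method does not control how many generalized diagonals crowd into a set of directions of small measure. It also gives no asymptotic formula and no count of periodic trajectories.
\end{rmk}

\subsection*{The method.}
We replace the induction on complexes by a mean value inequality for Dirichlet energy, applied to the logarithm of the distance to the singular set. The two sides of the inequality have the same divergent term at the cone points. After it is cancelled, what remains says that saddle connections can become shorter on average only if their future lengths are unpredictable. But the logarithms of these lengths are Lipschitz functions on the hyperbolic plane, and a Lipschitz function is predictable at most scales.

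The paper is arranged as follows. Section~\ref{sec:statements} states two theorems on translation surfaces, and Section~\ref{sec:prelim} sets up notation and proves the energy inequality. Section~\ref{sec:isolated} bounds an error term. Section~\ref{sec:drift} contains the main estimate. Sections~\ref{sec:circles} and~\ref{sec:gaps} prove the two theorems, and Section~\ref{sec:billiards} applies them to polygons.

\section{Non-divergence}\label{sec:statements}

\subsection*{Definitions and notation.}
Let $S$ be a compact translation surface, and let $\Sigma\subset S$ be a non-empty finite set containing the cone points. A \emph{saddle connection} is a straight segment that meets $\Sigma$ exactly in its endpoints. Throughout, we assume that
\begin{equation}\label{eq:normal}
\text{every saddle connection of $S$ has length at least $2$.}
\end{equation}
Let $\cD$ be the set of outgoing directions at points of $\Sigma$. It is a disjoint union of circles, and we denote its total length by $2\pi m$. The map $\arg\colon\cD\to\R/2\pi\mathbb Z$ is a covering of degree $m$. An oriented saddle connection $\gamma$ has an initial direction $a_\gamma\in\cD$.

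For $a\in\cD$, use coordinates along and across $a$ on the half-plane of directions within $\pi/2$ of $a$. Say that $a$ is \emph{$(T,h)$-clear} if no saddle connection leaving in this half-plane ends in the rectangle $(0,T]\times[-h,h]$. The rectangle is then immersed in $S\smallsetminus\Sigma$.

\subsection*{Statement of the main results.}
In Sections~\ref{sec:statements}--\ref{sec:gaps}, the letters $C$ and $c$ denote positive \emph{absolute} constants, which may change from line to line.

\begin{thm}\label{thm:nondiv}
For $T\ge3$ and $0<\epsilon\le1$, the proportion of $a\in\cD$ that are not $(T,T^{-1-\epsilon})$-clear is at most
\[
C\exp\bigl(-c\,\epsilon\,(\log\log T)^{1/8}\bigr).
\]
\end{thm}

For the estimate in the other direction, let $\Sigma_0\subset\Sigma$ contain the cone points, and suppose that every point of $S$ is within distance $R$ of $\Sigma_0$, where $R\ge1$. Say that $a\in\cD$ is \emph{$(T,\beta)$-unobstructed} if every ray whose direction is within $\beta$ of $a$ avoids $\Sigma_0$ during the time interval $(0,T]$.

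\begin{thm}\label{thm:gaps}
For $T\ge3$ and $0<\epsilon\le1$, the proportion of $a\in\cD$ that are $(T,T^{-2+\epsilon})$-unobstructed is at most
\[
C\exp\bigl(-c\,\epsilon\,(\log\log T)^{1/8}\bigr)+CR^3\,T^{-\epsilon/4}\sqrt{\log(RT)}.
\]
\end{thm}

\section{Preliminaries}\label{sec:prelim}

Instead of moving $S$ by $\SL(2,\R)$, we keep $S$ fixed and vary the norm with which it is measured.

\begin{notation}\label{not:main}\
\begin{itemize}
\item $\HH$ is the set of Euclidean norms on $\R^2$ that induce the standard area form, and $o\in\HH$ is the standard norm. With the metric $\dist(z,z')=\max_{v\ne0}\log(|v|_z/|v|_{z'})$, the space $\HH$ is a hyperbolic plane of curvature $-4$.

\item $z(t,\theta)$ is the norm that shrinks the direction $\theta$ by $e^{-t}$ and stretches the perpendicular direction by $e^t$. The curves $t\mapsto z(t,\theta)$ are the unit speed geodesic rays from $o$.

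\item Given $z'\in\HH$ and $L>0$, we write $\Av$ for the average over $z$ in the circle of radius $L$ about $z'$. For every $v\neq0$,
\begin{equation}\label{eq:cosh}
\Av\log\frac{|v|_z}{|v|_{z'}}
=\frac1{4\pi}\int_0^{2\pi}\log\bigl(e^{-2L}\cos^2\alpha+e^{2L}\sin^2\alpha\bigr)\,d\alpha
=\log\cosh L\ge L-\log2 .
\end{equation}

\item Each $z\in\HH$ gives a flat metric on $S$. In this metric, $d_z$ is the distance to $\Sigma$, $da_z$ is angular measure on $\cD$, and $Q_z(w)=\int_S|\nabla w|_z^2$ is the Dirichlet energy. The area form does not depend on $z$.

\item The \emph{cut locus} is the set of points with more than one shortest path to $\Sigma$. It is the $1$-skeleton of the Voronoi decomposition (see \cite{MS}). Let $\tau_z(a)$ be the distance at which the ray $a\in\cD$ first meets it. Then $\tau_z$ is continuous, and the pairs $(a,r)$ with $0<r<\tau_z(a)$ are polar coordinates on the complement of $\Sigma$ and the cut locus, with $d_z=r$. In particular,
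\begin{equation}\label{eq:area}
\area\{d_z<r\}\le\pi mr^2 .
\end{equation}
Put $g_z=\log^+(1/\tau_z)$.

\item The half-turn $a\mapsto a+\pi$ of $\cD$ does not depend on $z$. Partition $\cD$ into $2m$ arcs $H$ of the form $[a,a+\pi)$. Each has $da_z$-measure $\pi$ for every $z$. Let $H^+$ be the union of $H$ and its neighbours.

\item The \emph{depth} of $H$ at $z$ is
\[
\psi_z(H)=\max\{\,\log^+(2/|\gamma|_z) : a_\gamma\in H^+\,\}.
\]
\end{itemize}
\end{notation}

\begin{lem}\label{lem:depth}
The function $z\mapsto\psi_z(H)$ is $1$-Lipschitz and vanishes at $o$. For $a\in H$,
\[
g_z(a)\le\psi_z(H)\le\max_{|b-a|\le2\pi}g_z(b).
\]
\end{lem}

\begin{proof}
The first assertion follows from the definitions and \eqref{eq:normal}. Let $r=e^{-\psi_z(H)}$. The open half-disc of radius $2r$ with axis $a$ is immersed in $S\smallsetminus\Sigma$. It contains the open disc of radius $r$ centred at distance $r$ along $a$, so $\tau_z(a)\ge r$. This is the left inequality. The right one holds because $\tau_z(a_\gamma)\le|\gamma|_z/2$.
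\end{proof}

The next lemma expresses the subharmonicity of energy on a Teichm\"uller disc (compare \cite{To}). Its proof is the Fourier series argument of Guillemin and Kazhdan \cite{GK}. Identities of this type were used on flat surfaces by Forni \cite{Fo1} and by Forni and Moll \cite{FM}; compare also \cite{OA}. We need the constant to be exactly $1$.

\begin{lem}\label{lem:energy}
Let $w_z\colon S\to\R$ be uniformly Lipschitz functions that depend continuously on the point $z$ of a circle about $z'$. Then
\[
Q_{z'}(\Av w_z)\le\Av Q_z(w_z).
\]
\end{lem}

\begin{proof}
Choose coordinates in which $z'$ is the standard norm. Write $z=z(L,\alpha)$ and $w_z=\sum_n w_ne^{in\alpha}$, so that $w_0=\Av w_z$. The derivatives along and across the direction $\alpha$ are
\[
X=e^{i\alpha}\partial+e^{-i\alpha}\bar\partial,\qquad Y=i(e^{i\alpha}\partial-e^{-i\alpha}\bar\partial).
\]
Since $w_n$ is Lipschitz and $S$ is closed, $\int_S dw_n\wedge d\overline{w_n}=0$. Hence $\|\partial w_n\|^2=\|\bar\partial w_n\|^2=:E_n$, and $4E_n=\|\nabla w_n\|^2$. The $n$th Fourier coefficients of $Xw$ and $-iYw$ are $\partial w_{n-1}\pm\bar\partial w_{n+1}$. The real part of their inner product is $E_{n-1}-E_{n+1}$. As $E_n\to0$ when $|n|\to\infty$,
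\[
2E_0\le\sum_{n\text{ odd}}|E_{n-1}-E_{n+1}|\le\|Xw\|\,\|Yw\|,
\]
where the last two norms are taken over $S$ and the normalized circle. Therefore
\[
Q_{z'}(w_0)=4E_0\le e^{2L}\|Xw\|^2+e^{-2L}\|Yw\|^2=\Av Q_z(w_z).\qedhere
\]
\end{proof}

\section{Isolated saddle connections}\label{sec:isolated}

The energy computation in Section~\ref{sec:drift} produces $g_z$, whereas it is $\psi_z$ that is Lipschitz. In this section we bound the difference
\[
\cB(z)=\pi\sum_H\psi_z(H)-\int_{\cD}g_z\,da_z\ \ge0 .
\]

\begin{prop}\label{prop:error}
For every $t\ge0$, the mean of $\cB(z(t,\theta))$ over $\theta$ is at most $Cm\log(t+2)$.
\end{prop}

Call a saddle connection \emph{$\rho$-isolated} at $z$ if it has length at most $\rho$ and is crossed by no saddle connection of length at most $\rho$. Let $N_z(\rho)$ be the number of these. In the next two lemmas, $\rho$ runs over $\frac12,\frac14,\frac18,\dots$. Together they prove the proposition.

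\begin{lem}\label{lem:geom}
For every $z$, we have $\cB(z)\le Cm+C\sum_\rho N_z(\rho)$.
\end{lem}

\begin{proof}
We work in the metric $z$ and drop it from the notation.

\emph{Step 1: reduction to a neighbourhood of the cut locus.}
The set $\{\tau>r\}\subset\cD$ is a union of arcs and whole circles. Let $A_r$ consist of the points of these arcs that are within $2\pi$ of an end, and let $A_r'$ consist of those within $10^{-3}$ of an end. Then $|A_r|\le C|A'_r|$. By Lemma~\ref{lem:depth},
\[
\cB\le\int_0^1|A_r|\,\frac{dr}r\le C\int_0^1|A'_r|\,\frac{dr}r=C\int_{\cC}d^{-2},
\]
where $\cC\subset S$ is the set with polar coordinates $r<1$, $a\in A'_r$. Every $x\in\cC$ is within $10^{-3}d(x)$ of the cut locus.

\emph{Step 2: a convex function.}
Fix $x\in\cC$, and let $r=d(x)$. Develop the rays from $x$ into the plane, so that $x=(0,r)$ and a nearest point of $\Sigma$ is at the origin. Let $V$ be the discrete set of points at which these rays first meet $\Sigma$.

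Suppose $|\xi-x|<r/2$. The open disc of radius $d(\xi)$ about $\xi$ is immersed in $S\smallsetminus\Sigma$ and contains $x$. Being convex, it misses $V$, and the points of $\Sigma$ on its boundary belong to $V$. So $d(\xi)$ is the planar distance from $\xi$ to $V$, and
\begin{equation}\label{eq:u}
u(\xi):=\tfrac12\bigl(|\xi|^2-d(\xi)^2\bigr)=\max_{\zeta\in V}\bigl(\langle\xi,\zeta\rangle-\tfrac12|\zeta|^2\bigr).
\end{equation}
Thus $u$ is convex, $u\ge0$, and $u(x)=0$.

The Laplacian of $u$ is the pullback of a measure $\nu$ on the cut locus. On an edge with nearest points $\zeta,\zeta'$, this measure is $|\zeta-\zeta'|\,ds$. Each of $\zeta$ and $\zeta'$ sees the element $ds$ under the angle $|\zeta-\zeta'|\,ds/2d^2$. Hence
\begin{equation}\label{eq:nu}
\int d^{-2}\,d\nu=2\pi m .
\end{equation}

Let $\nu_x$ be the mass that $\Delta u$ gives to the disc $B(x,r/4)$. The mean $M(s)$ of $u$ on the circle of radius $s<r/4$ about $x$ is convex in $s$, and $M(0)=0$. So $M(s)\le sM'(s)\le\nu_x/2\pi$. The mean value inequality on discs of radius $r/8$ now gives
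\begin{equation}\label{eq:usmall}
u(\xi)\le\nu_x\qquad\text{for }|\xi-x|\le r/10 .
\end{equation}

\emph{Step 3: points with $\nu_x>\eta r^2$, where $\eta=10^{-5}$.}
By Fubini's theorem,
\[
\int_{\{\rho<d\le2\rho\}}\nu_x\,dx\le\pi\rho^2\,\nu\{\rho/2\le d\le3\rho\}.
\]
By Markov's inequality, the points under consideration with $\rho<d\le2\rho$ contribute at most $C\rho^{-2}\nu\{\rho/2\le d\le3\rho\}$ to $\int_{\cC}d^{-2}$. By \eqref{eq:nu}, the sum over $\rho$ is at most $Cm$.

\emph{Step 4: points with $\nu_x\le\eta r^2$.}
Rescale for the moment so that $r=1$. Let $Z=\{\zeta\in V:|\zeta|\le1/10\}$. This set contains the origin. Taking $\xi=x+\zeta/(10|\zeta|)$ in \eqref{eq:u} and \eqref{eq:usmall} gives
\[
\zeta_2+|\zeta|/20\le\eta\qquad\text{for }\zeta\in Z .
\]
Call a unit vector $n$ \emph{admissible} if $|n-(0,1)|\le1/40$. For such $n$ we have $\langle\zeta,n\rangle\le\eta-|\zeta|/40$ on $Z$. So every maximizer of $\langle\cdot,n\rangle$ on $Z$ has $|\zeta|\le40\eta$.

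We claim that some admissible $n$ has two maximizers. Otherwise, by connectedness, one point $\zeta_0$ is the unique maximizer for all of them. Take $y$ in the cut locus with $|y-x|\le10^{-3}$. If $\zeta\ne0$ is a point of $V$ nearest to $y$, then $\eta\ge u\bigl(y+\zeta/(20|\zeta|)\bigr)\ge u(y)+|\zeta|/20$, so $\zeta\in Z$. The direction of $y-\zeta_0$ is admissible, so $\zeta_0$ is strictly closer to $y$ than any other point of $Z$. Then $y$ is not in the cut locus, which proves the claim.

Fix such an $n$, and let $\zeta_0,\zeta_1$ be adjacent maximizers on the supporting line. Let $\Omega$ be the part of the disc $|\zeta|\le1/40$ that lies on or above this line. A segment from $x$ to a point of $\Omega$ is contained in $B(x,1)\cup B(0,1/10)$, so it can meet $V$ only at an endpoint on the line. Hence $\Omega$ is immersed in $S$, with no point of $\Sigma$ above the line. It follows that $\gamma=[\zeta_0,\zeta_1]$ is a saddle connection of length at most $80\eta$. A saddle connection that crosses $\gamma$ must pass through $\Omega$, so it is longer than $1/50$.

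Undo the rescaling. If $\rho<d(x)\le2\rho$, then $\gamma$ is $(\rho/64)$-isolated. Moreover, $x$ is reached from an endpoint of $\gamma$ by a segment of length at most $3\rho$ that makes an angle less than $\pi$ with $\gamma$. The points reached in this way from a given $\gamma$ have area at most $C\rho^2$. So the points of this step contribute at most $C\sum_\rho N(\rho/64)$ to $\int_{\cC}d^{-2}$.
\end{proof}

The covering argument in the next proof is due to Minsky and Weiss \cite{MW}. It is the part of their proof that needs no induction.

\begin{lem}\label{lem:sparse}
The mean of $\sum_\rho N_{z(t,\theta)}(\rho)$ over $\theta$ is at most $Cm\log(t+2)$.
\end{lem}

\begin{proof}
A family of pairwise non-crossing saddle connections extends to a triangulation with vertex set $\Sigma$. The triangulation has $2m$ triangles, so the family has at most $3m$ members. Put $K=t+2$.

At a fixed $z$, the saddle connections that are $\rho$-isolated for some $\rho$ do not cross one another. So there are at most $Cm\log K$ pairs $(\gamma,\rho)$ with $\gamma$ $\rho$-isolated and $|\gamma|_z>\rho/K$.

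To count the other pairs, fix $\rho$. By \eqref{eq:normal}, only the $O(t)$ values $\rho\ge e^{-t}$ occur. For $s\le1$, let $U_\gamma(s)=\{\theta\in\R/\pi\mathbb Z:|\gamma|_{z(t,\theta)}\le s\}$. If it is not empty, this set is a proper arc, whose half-length $\beta(s)$ satisfies
\[
\sin^2\beta(s)=\frac{s^2|\gamma|_o^{-2}-e^{-2t}}{e^{2t}-e^{-2t}} .
\]
Hence $|U_\gamma(\rho/K)|\le|U_\gamma(\rho)|/K$.

Consider those $\gamma$ that are $\rho$-isolated at some $\theta_\gamma\in U_\gamma(\rho)$. Cut $U_\gamma(\rho)$ at $\theta_\gamma$ into a left part and a right part. If the left parts for $\gamma$ and $\gamma'$ meet, then one of $\theta_\gamma,\theta_{\gamma'}$ lies in both arcs, so $\gamma$ and $\gamma'$ do not cross. The left parts therefore have multiplicity at most $3m$, and so do the right parts. Thus
\[
\sum_\gamma|U_\gamma(\rho/K)|\le\frac1K\sum_\gamma|U_\gamma(\rho)|\le\frac{6\pi m}K .
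\]
The sum of this over $\rho$ is at most $Cm$.
\end{proof}

\section{Drift}\label{sec:drift}

We now show that the depth cannot increase in a predictable way. Fix a threshold $J\ge0$, and put $\phi_z(H)=\max(\psi_z(H),J)$. Given a circle of radius $L$ about $z'$, define the \emph{drift} and the \emph{fluctuation} of $H$ by
\[
b(H)=\Av\phi_z(H)-\phi_{z'}(H),\qquad
\sigma(H)=\Av\bigl|\phi_z(H)-\Av\phi_z(H)\bigr| .
\]
By the Lipschitz property, $|b|\le L$ and $\sigma\le L$.

\begin{prop}[The key estimate]\label{prop:drift}
If $L\ge1$ and $\dist(o,z')\le t$, then
\[
\sum_H\frac{b(H)_+^2}{L}\le C\sum_H\sqrt{L\,\sigma(H)}+C\Av\cB(z)+Cm\log(t+2).
\]
\end{prop}

\begin{proof}
Choose $D>J+t+5L$, and let
\[
w_z=\min\bigl(D,\max(J,\log(1/d_z))\bigr),\qquad W=\Av w_z .
\]

\emph{The upper bound for the energy.}
In polar coordinates for the metric $z$, we find $Q_z(w_z)=\int\bigl(D-\max(J,g_z)\bigr)\,da_z$. Truncation at $J$ does not increase the difference $\psi_z-g_z$. So Lemma~\ref{lem:energy} gives
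\begin{equation}\label{eq:upper}
Q_{z'}(W)\le\pi\sum_H\bigl(D-\Av\phi_z(H)\bigr)+\Av\cB(z).
\end{equation}

\emph{The lower bound along one ray.}
Fix $H$ and $a\in H$. Abbreviate $\phi_{z'}(H)$ to $\phi'$ and $\Av\phi_z(H)$ to $\bar\phi$. For $y\ge\phi'$, let $x_y$ be the point at $z'$-distance $e^{-y}$ along the ray $a$, and put $f_a(y)=W(x_y)$. By Lemma~\ref{lem:depth}, $e^{-\phi'}\le\tau_{z'}(a)$. So these rays lie in the domain of polar coordinates for $z'$, and
\begin{equation}\label{eq:radial}
Q_{z'}(W)\ge\int_{\cD}\int_{\phi'}^\infty f_a'(y)^2\,dy\,da_{z'} .
\end{equation}
Also $e^{-y-L}\le d_z(x_y)\le e^{-y+L}$. In particular $f_a(D+L)=D$.

Put $\ell=\bar\phi+\sqrt{L\sigma}$ and $y_1=\ell+L$. Note that $\ell\ge J$ and $y_1\ge\phi'$. For every $z$ on the circle, $\ell\le w_z(x_{y_1})\le\ell+2L$. By Markov's inequality, $\phi_z(H)\le\ell$ outside a proportion $\sqrt{\sigma/L}$ of the circle. When $\phi_z(H)\le\ell$, the segment from $\Sigma$ to $x_{y_1}$ has $z$-length at most $e^{-\ell}\le\tau_z(a)$, so it realizes $d_z(x_{y_1})$. In this case
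\[
w_z(x_{y_1})=\ell+L-\log(|v|_z/|v|_{z'}),
\]
where $v$ is a vector in the direction $a$. From \eqref{eq:cosh} we obtain
\begin{equation}\label{eq:middle}
\ell\le f_a(y_1)\le\ell+\log2+2\sqrt{L\sigma}.
\end{equation}
Since $f'^2\ge2f'-1$, it follows that
\begin{equation}\label{eq:inner}
\int_{y_1}^{D+L}f_a'^2\ge2\bigl(D-f_a(y_1)\bigr)-(D-\ell)\ge D-\bar\phi-5\sqrt{L\sigma}-2\log2 .
\end{equation}
This already accounts for the main term of \eqref{eq:upper}.

Now suppose $b>0$, and let $s\in[0,1]$. The interval $[\phi'+s,y_1]$ has length between $0$ and $3L$, and $f_a(y_1)\ge\phi'+b$. Use $f'^2\ge2qf'-q^2$ with $q=b/3L\le1/3$. This gives
\begin{equation}\label{eq:outer}
\int_{\phi'+s}^{y_1}f_a'^2\ge\frac{b^2}{3L}-\bigl(f_a(\phi'+s)-\phi'\bigr)_+ .
\end{equation}

\emph{The outer ends of the rays.}
We claim that
\begin{equation}\label{eq:ends}
\int_{\cD}\int_0^1\bigl(f_a(\phi'+s)-\phi'\bigr)_+\,ds\,da_{z'}\le Cm\log(t+2).
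\end{equation}
By convexity it is enough to prove this with a single $w_z$ in place of $W$. The integer part $j$ of $\phi'$ takes at most $t+2$ values as $H$ varies. For a given $j$, the map $(a,s)\mapsto x_{\phi'+s}$ is injective for $s>0$, with Jacobian at least $e^{-2j-4}$. If $u>0$ and $w_z>\phi'+u$, then $d_z<e^{-j-u}$. By \eqref{eq:area}, the set of $(a,s)$ at which $w_z(x_{\phi'+s})-\phi'>u$ therefore has measure at most
\[
\min\bigl(2\pi m,\ C(t+2)\,m\,e^{-2u}\bigr).
\]
Integrating over $u$ proves \eqref{eq:ends}.

To finish, insert \eqref{eq:inner} and the mean over $s$ of \eqref{eq:outer} into \eqref{eq:radial}, and compare with \eqref{eq:upper}. Every $H$ has angular measure $\pi$, so the terms $D-\bar\phi$ cancel exactly. What remains, with \eqref{eq:ends}, is the stated inequality.
\end{proof}

\section{Averages over large circles}\label{sec:circles}

Choose the arc $H$ and the angle $\theta$ uniformly and independently. Write $\PP$ and $\EE$ for probability and expectation, and put $\psi(s)=\psi_{z(s,\theta)}(H)$. This is a random $1$-Lipschitz function with $\psi(0)=0$.

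\begin{lem}\label{lem:step}
Let $t$ exceed a suitable absolute constant, let $J\ge0$, and put
\[
\mu=\sup_{s\le t}\PP\bigl(\psi(s)>J-t^{2/3}\bigr).
\]
Then $\EE(\psi(t)-J)_+\le Ct\bigl(\mu(\log t)^{-1/8}+t^{-1/12}\bigr)$.
\end{lem}

\begin{proof}
\emph{Choice of a scale.}
Let $\phi=\max(\psi,J)$. For each $L=2^{-k}t$ in $[t^{1/3},t^{2/3}]$, choose $s$ uniformly among the odd multiples of $L$ in $(0,t)$, and put
\[
X^+=\frac{\phi(s+L)-\phi(s)}L,\qquad X^-=\frac{\phi(s)-\phi(s-L)}L .
\]
Up to normalization, the numbers $X^+-X^-$ are Haar coefficients of $d\phi/ds$ on $[0,t]$. This derivative is bounded by $1$ and vanishes almost everywhere on $\{\psi\le J\}$. So Bessel's inequality gives $\sum_L\EE(X^+-X^-)^2\le4\mu$.

There are at least $c\log t$ values of $L$. Fix one for which $\EE(X^+-X^-)^2\le C\mu/\log t$. Both $X^\pm$ vanish unless $\psi(s)>J-L$, so the Cauchy--Schwarz inequality gives
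\begin{equation}\label{eq:omega}
\omega:=\EE|X^+-X^-|\le C\mu(\log t)^{-1/2}.
\end{equation}
By telescoping,
\begin{equation}\label{eq:tele}
\tfrac1t\,\EE(\psi(t)-J)_+=\tfrac12\,\EE(X^++X^-)\le\EE X^++\omega .
\end{equation}

\emph{From rays to circles.}
Let $z'=z(s,\theta')$, with $\theta'$ uniform, and let $z$ be a uniform point of the circle of radius $L$ about $z'$. Write $z=z(s+L-\kappa,\theta)$, where $\kappa\ge0$. By rotational symmetry, $\theta$ is uniform and independent of $(H,s,\kappa)$. Applying \eqref{eq:cosh} to a vector with $|v|_{z'}=e^s|v|_o$ shows that $\EE\kappa\le\log2$.

Triangles in $\HH$ are uniformly thin. So the rays from $o$ through $z'$ and through $z$ stay within distance $C$ of each other up to time $s-\kappa/2$, and within $\kappa+C$ up to time $s$. The Lipschitz property now gives
\[
\phi_z(H)-\phi_{z'}(H)=LX^+(\theta)+O(\kappa+1),\qquad LX^-(\theta)=LX^-(\theta')+O(\kappa+1).
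\]
The number $\phi_{z'}(H)+LX^-(\theta')$ does not depend on $z$, and $\sigma(H)$ is at most twice the mean distance of $\phi_z(H)$ from any such number. Hence
\begin{equation}\label{eq:bsigma}
\EE b=L\,\EE X^++O(1),\qquad \EE\sigma\le2L\omega+C .
\end{equation}

\emph{Application of the key estimate.}
Since $\dist(o,z)\le t$, Proposition~\ref{prop:error} gives $\EE\cB(z)\le Cm\log t$. Both $b$ and $\sigma$ vanish outside the event $\psi_{z'}(H)>J-L$, which has probability at most $\mu$. Averaging Proposition~\ref{prop:drift} over $z'$ and dividing by $2mL$, we get
\[
\frac{\EE b_+^2}{L^2}\le C\sqrt{\frac{\mu\,\EE\sigma}L}+\frac{C\log t}L\le C\bigl(\mu(\log t)^{-1/4}+t^{-1/6}\bigr).
\]
Therefore
\[
\frac{\EE b}L\le\frac{\sqrt{\mu\,\EE b_+^2}}L\le C\bigl(\mu(\log t)^{-1/8}+t^{-1/12}\bigr).
\]
Combine this with \eqref{eq:omega}, \eqref{eq:tele} and \eqref{eq:bsigma}.
\end{proof}

\begin{thm}\label{thm:depth}
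For $t>1$ and $0<\epsilon\le1$,
\[
\PP\bigl(\psi(t)>\epsilon t\bigr)\le C\exp\bigl(-c\,\epsilon\,(\log t)^{1/8}\bigr).
\]
\end{thm}

\begin{proof}
We may assume that $t$ is large. Put $\mu(J)=\sup_{s\le t}\PP(\psi(s)>J)$ and $\Lambda=C_1t(\log t)^{-1/8}$, where $C_1$ is a large absolute constant. Then $\Lambda\ge t^{2/3}$.

Let $J\ge0$. If $s\le\Lambda$, then $\psi(s)\le\Lambda$. If $\Lambda<s\le t$, apply Lemma~\ref{lem:step} at time $s$ with threshold $J+\Lambda$. Markov's inequality gives
\[
\PP\bigl(\psi(s)>J+2\Lambda\bigr)\le\frac{Ct}\Lambda\bigl(\mu(J)(\log t)^{-1/8}+t^{-1/12}\bigr).
\]
So $\mu(J+2\Lambda)\le\frac12\mu(J)+t^{-1/13}$. By induction, $\mu(2k\Lambda)\le2^{-k}+2t^{-1/13}$. Take $k=\lfloor\epsilon t/2\Lambda\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nondiv}]
Put $h=T^{-1-\epsilon}$, and define $t$ by $e^{2t}=T/h$. Thus $t=(1+\epsilon/2)\log T$. Suppose that $a\in H$ is not $(T,h)$-clear, and let $z=z(t,\arg a)$. Some saddle connection starting in $H^+$ has $z$-length at most $\sqrt{2Th}$. Hence
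\[
\psi_z(H)>\tfrac\epsilon2\log T\ge\epsilon t/3 .
\]
The map $\arg$ is injective on each $H$. So the proportion of such $a$ is at most $2\,\PP(\psi(t)>\epsilon t/3)$, and Theorem~\ref{thm:depth} applies.
\end{proof}

\section{Large gaps}\label{sec:gaps}

A large gap produces points that are far from $\Sigma_0$ in the deformed metric. The energy inequality shows that there are few such points.

\begin{lem}\label{lem:far}
Let $t\ge0$, and let $w_\theta=\bigl(\dist_{z(t,\theta)}(\,\cdot\,,\Sigma_0)-1\bigr)_+$. Then
\[
\int_0^{2\pi}\!\!\int_Sw_\theta\,dx\,d\theta\le CR^3m\sqrt{t+\log R}.
\]
\end{lem}

\begin{proof}
Let $W$ be the mean of $w_\theta$ over $\theta$. By Lemma~\ref{lem:energy}, $Q_o(W)\le\area S$. The function $W$ vanishes within distance $e^{-t}$ of $\Sigma_0$. Use polar coordinates on the Voronoi cells of $\Sigma_0$ in the metric $o$. Along each ray, the Cauchy--Schwarz inequality gives
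\[
W^2\le\log(Re^t)\int|\partial_rW|^2\,r\,dr .
\]
Integrating, we get $\int_SW^2\le R^2\log(Re^t)\area S$. Finally, apply Cauchy--Schwarz once more and use $\area S\le\pi R^2m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaps}]
The bound is trivial unless $T^{\epsilon/2}\ge40$, so assume this. Put $\beta=T^{-2+\epsilon}$ and $h=T^{-1-\epsilon/4}$. Let $G$ be the set of $a$ that are both $(T,\beta)$-unobstructed and $(T,h)$-clear. By Theorem~\ref{thm:nondiv}, it is enough to bound $|G|$.

For $a\in G$, $s\in[T/4,T/2]$ and $|u|\le h/2$, let $x(a,s,u)\in S$ be the point $(s,u)$ of the rectangle of $a$. The map
\[
(a,s,u)\mapsto\bigl(x(a,s,u),\arg a\bigr)
\]
preserves measure locally. We check that it is injective. Suppose $(a,s,u)$ and $(a',s',u')$ have the same image, with $s'\le s$. Following the ray $a'$ backwards inside the rectangle of $a$, we find a point of $\Sigma$ at $(s-s',u-u')$. Since $a$ is clear, $s=s'$. Then \eqref{eq:normal} forces $u=u'$, and so $a=a'$.

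The rectangle centred at $x(a,s,u)$ with half-sides $T/20$ and $\beta T/20$ lies in the unobstructed sector about $a$. Define $t$ by $e^{-2t}=\beta$. In the metric $z(t,\arg a)$, this rectangle is a square of half-side $T^{\epsilon/2}/20$. So $w_\theta(x)\ge T^{\epsilon/2}/40$ on the image of our map. Lemma~\ref{lem:far} now gives
\[
|G|\cdot\frac{Th}4\cdot\frac{T^{\epsilon/2}}{40}\le CR^3m\sqrt{\log(RT)},
\]
which is the required bound.
\end{proof}

\section{Polygonal billiards}\label{sec:billiards}

By a polygon we mean a compact connected region bounded by finitely many disjoint simple polygonal curves, with no angle equal to $\pi$. At a boundary point we consider only the directions that point into the interior. Fix $P$ and $p$, and let $F$ consist of $p$ and the vertices. Rescaling $P$ does not affect Theorem~\ref{thm:main}. So we may assume that, within distance $3$ of each point of $F$, the polygon is a disc or a sector centred at that point and contains no other point of $F$.

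\begin{prop}\label{prop:polygon}
Let $0<\epsilon\le1$, and let $T$ be sufficiently large. Outside a set of directions at $p$ of measure at most $C_P\exp\bigl(-c\,\epsilon\,(\log\log T)^{1/8}\bigr)$, we have
\[
r_T(\theta)\ge T^{-1-2\epsilon}\qquad\text{and}\qquad|I_T(\theta)|\le3T^{-2+\epsilon}.
\]
\end{prop}

\begin{proof}
Move the line through each side slightly, so that its direction becomes a rational multiple of $\pi$. This gives rational polygons $P_n\to P$. Choose $p_n\to p$ in the interior of $P_n$, on the corresponding side, or at the corresponding vertex, according to the position of $p$.

Let $S_n$ be the unfolding of $P_n$, made of $k_n$ copies of $P_n$. Let $\Sigma_0$ be the preimage of the vertices, and let $\Sigma$ be the union of $\Sigma_0$ with the preimage of $p_n$. For large $n$, condition \eqref{eq:normal} holds, and $R$ can be chosen independently of $n$. Each direction at $p_n$ has $k_n$ lifts to $\cD$, and $|\cD|\le2\pi|F|\,k_n$. So Theorems~\ref{thm:nondiv} and~\ref{thm:gaps} bound the measure of the corresponding sets of directions at $p_n$, uniformly in $n$.

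Fix $T$, and discard the countably many directions whose trajectories in $P$ ever hit a vertex. Suppose $r_T(\theta)<T^{-1-2\epsilon}$. Then the same strict inequality holds in $P_n$ for large $n$. On $S_n$, each lifted ray passes within $T^{-1-2\epsilon}$ of $\Sigma$ at a time in $[1,T]$. So no lift of $\theta$ is $(T+1,(T+1)^{-1-\epsilon})$-clear. Fatou's lemma and Theorem~\ref{thm:nondiv} bound the measure of these $\theta$.

Now put $\beta=T^{-2+\epsilon}$. At least one third of each $T$-gap longer than $3\beta$ consists of directions $\theta$ for which $[\theta-\beta,\theta+\beta]$ is contained in the gap. By compactness, this closed interval contains no $T$-singular direction of $P_n$ when $n$ is large. So the lifts of $\theta$ are $(T,\beta)$-unobstructed. Fatou's lemma and Theorem~\ref{thm:gaps} complete the proof, since for large $T$ the second term in that theorem is smaller than the first.
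\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\epsilon$, and define $T_j$ by $\log T_j=(1+\epsilon)^j$. The exceptional set of Proposition~\ref{prop:polygon} at time $T_j$ has measure at most $C_P\exp(-c_\epsilon j^{1/8})$, which is summable. By the Borel--Cantelli lemma, almost every $\theta$ lies in only finitely many of these sets. Both $r_T$ and $|I_T|$ decrease with $T$, and $T_{j+1}=T_j^{1+\epsilon}$. Letting $\epsilon\to0$ along a sequence, we conclude that for almost every $\theta$,
\begin{equation}\label{eq:two}
r_T(\theta)\ge T^{-1-o(1)},\qquad|I_T(\theta)|\le T^{-2+o(1)}.
\end{equation}

For such $\theta$ and large $T$, both ends of $I_T(\theta)$ are $T$-singular. The nearer one reaches a vertex at a time $s\le T$. We have $s\ge1$, because there are only finitely many $1$-singular directions and $\theta$ is not one of them. On the gap, the position at time $s$ is an $s$-Lipschitz function of the direction. Hence
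\[
r_T(\theta)\le T\Delta_T(\theta)\le T|I_T(\theta)| .
\]
Together with \eqref{eq:two}, this gives all three assertions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
By Egorov's theorem and monotonicity in $T$, there are sets $E$, with complements of arbitrarily small measure, on which $\log|I_T|/\log T\to-2$ uniformly. The gaps that meet such a set cover it, are disjoint, and each have length $T^{-2+o(1)}$. This proves (1). For (2), intersect the given set with one of these sets in positive measure.
\end{proof}

\end{document}
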